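\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}
\title[Shrinking targets and the Poisson law]{Shrinking targets and the Poisson law for diffeomorphisms of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an invariant measure of positive entropy for a $C^{1+\alpha}$ diffeomorphism of a closed manifold. We show that if correlations of pairs of Lipschitz functions decay superpolynomially, then the visits to most small balls are approximately a Poisson process. We assume no multiple mixing and no Markov or product structure, and zero Lyapunov exponents are allowed. When $\mu$ is smooth, a polynomial rate suffices and the Poisson law holds at almost every center. In particular, it holds for every exponentially mixing volume preserving diffeomorphism. For the latter we also prove the strong Borel--Cantelli lemma for every nested sequence of balls.
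\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $d$, and let $f$ be a $C^{1+\alpha}$ diffeomorphism of $M$, $0<\alpha\le 1$, preserving a Borel probability measure $\mu$. The first hitting time of a set $B$ is $\tau_B(y)=\min\{k\ge1: f^ky\in B\}$. Logarithm laws for the hitting times of shrinking sets go back to Sullivan's work on cusp excursions \cite{Su}. It is now understood that they follow from an estimate of the form
\begin{equation}\label{mix}
\Big|\int \Psi_1\cdot\Psi_2\circ f^k\,d\mu-\mu(\Psi_1)\mu(\Psi_2)\Big|\le\theta(k)\,\|\Psi_1\|_{\Lip}\|\Psi_2\|_{\Lip},
\end{equation}
where $\|\Psi\|_{\Lip}$ is the sum of $\sup|\Psi|$ and the Lipschitz constant of $\Psi$. We call $\mu$ {\it superpolynomially mixing} if \eqref{mix} holds with $\theta(k)=O(k^{-p})$ for every $p$, and {\it exponentially mixing} if it holds with $\theta(k)=O(e^{-\eta k})$ for some $\eta>0$. By smoothing, both notions are unchanged if the Lipschitz norm is replaced by a fixed $C^l$ norm.

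Galatolo \cite{Ga} showed that superpolynomial mixing implies
\begin{equation}\label{loglaw}
\lim_{r\to0}\frac{\log\tau_{B(x,r)}(y)}{-\log\mu(B(x,r))}=1\quad\text{for $\mu$-a.e. $y$},
\end{equation}
whenever the local dimension of $\mu$ at $x$ exists and is positive and finite. Kelmer and Oh \cite{KO} proved such laws for general regular targets under the geodesic flow of a geometrically finite hyperbolic manifold. Their method uses only exponential mixing, and it also locates the critical shrinking rate up to logarithmic factors.

In this paper we ask how much more is contained in \eqref{mix}. There are two questions.
\begin{enumerate}
\item (Limit law) Does \eqref{mix} determine the limiting distribution of $\mu(B)\tau_B$, and of the later visits to $B$?
\item (Exact threshold) Does it give a Borel--Cantelli lemma with no logarithmic loss?
\end{enumerate}

The expected limit in (1) is a Poisson process. To state this precisely, fix disjoint bounded intervals $I_1,\dots,I_m\subset(0,\infty)$. For a set $B$, consider the random variables on $(M,\mu)$ given by
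$$\mathcal N_j(y)=\#\{k\ge1: f^ky\in B,\ k\mu(B)\in I_j\},\qquad 1\le j\le m.$$
Let $\Delta(B)$ be the total variation distance between their joint law and that of independent Poisson variables with means $|I_1|,\dots,|I_m|$. A shrinking family of sets {\it satisfies the Poisson law} if $\Delta(B)\to0$ along the family, for every choice of intervals. In that case $\mu\{\mu(B)\tau_B>t\}\to e^{-t}$ for all $t>0$.

The $n$-th moment of $\mathcal N_j$ is a sum of $n$-fold correlations, and \eqref{mix} controls only $n=2$. Accordingly, the existing proofs of the Poisson law use more than \eqref{mix}. They rely on Markov partitions \cite{Hi}, on equidistribution of the unstable leaves of a partially hyperbolic map \cite{Do}, on Young towers \cite{CC,HW,PS}, on exponential mixing of all orders \cite{DFL,BG,GO}, or on a product structure with a strongly chaotic factor \cite{Au}. We show that positive entropy can take the place of such hypotheses.

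\subsection{The Poisson law}
Our main result concerns arbitrary invariant measures.

\begin{thm}\label{t1}
Suppose that $h_\mu(f)>0$ and that $\mu$ is superpolynomially mixing. Then, for every choice of intervals,
$$\lim_{r\to0}\ \frac1r\int_r^{2r}\!\!\int_M\Delta(B(x,t))\,d\mu(x)\,dt=0 .$$
\end{thm}

Thus at every sufficiently small scale, the visits to most balls are nearly Poisson. The average over $t$ serves only to discard balls whose mass is concentrated near their boundary.

\subsection{Smooth measures}
We call $\mu$ {\it smooth} if it has a smooth positive density with respect to the volume. In this case no averaging is needed, and a fixed polynomial rate is enough.

\begin{thm}\label{t2}
Suppose that $\mu$ is smooth, that $h_\mu(f)>0$, and that \eqref{mix} holds with $\theta(k)=O(k^{-p})$ for some $p>2+2/d$. Then for $\mu$-a.e. $x$, the balls $B(x,r)$ satisfy the Poisson law as $r\to0$.
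\end{thm}

Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR} proved that an exponentially mixing smooth measure is Bernoulli. In particular it has positive entropy, and we get the following.

\begin{cor}\label{c1}
If $\mu$ is smooth and exponentially mixing, then for $\mu$-a.e. $x$, the balls $B(x,r)$ satisfy the Poisson law as $r\to0$.
\end{cor}

\begin{rem}
\begin{enumerate}
\item Positive entropy alone does not suffice, as the product of an Anosov automorphism with a suitable Liouville rotation shows. See \cite{GRS} for skew products with polynomial decay of correlations and degenerate return time statistics.
\item Our results are for discrete time and closed manifolds, and they come with no error term. In the special classes that they treat, several of the works cited above give rates of convergence, or convergence at almost every center for a singular measure. We do not recover these refinements.
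\end{enumerate}
\end{rem}

\subsection{Shrinking rate threshold}
For smooth measures we also answer question (2), with no exceptional centers.

\begin{thm}\label{t3}
Suppose that $\mu$ is smooth and exponentially mixing.
\begin{enumerate}
\item There is $C>0$ such that for every ball $B$ and every $n\ge1$,
$$\Big\|\frac1n\sum_{k=1}^n1_B\circ f^k-\mu(B)\Big\|_2^2\le C\,\frac{\mu(B)}n .$$
\item Let $B_1\supset B_2\supset\cdots$ be balls, and suppose that $E_n:=\sum_{k\le n}\mu(B_k)\to\infty$. Then for $\mu$-a.e. $y$,
$$\#\{k\le n: f^ky\in B_k\}=E_n+O_y\big(E_n^{1/2}(\log E_n)^2\big)\quad\text{as }n\to\infty.$$
\end{enumerate}
\end{thm}

Part (1) is the effective mean ergodic theorem of \cite{KO}, in the present setting, without its factor $|\log\mu(B)|$. By part (2), almost every orbit enters nested balls $B_k$ infinitely often if and only if $\sum\mu(B_k)=\infty$. Such lemmas were known for Anosov and partially hyperbolic systems \cite{CK,Do}, and under additional assumptions on short returns or on the radii \cite{HNPV,DFL}. Mixing without a rate does not imply them \cite{Fa}.

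\subsection{Examples}
Consider the time-one map of the geodesic flow or of the frame flow of a Zariski dense convex cocompact hyperbolic manifold, with the Bowen--Margulis--Sullivan measure. The entropy is the critical exponent, and exponential mixing is proved in \cite{St,SW}. The support of the measure is compact, so we may cut off the generating vector field and regard the flow as a flow on a closed manifold. Theorem \ref{t1} then upgrades the discrete time logarithm law of \cite{KO} to a limit law for most balls.

Theorem \ref{t1} also applies to the measure of maximal entropy of every topologically mixing $C^\infty$ surface diffeomorphism of positive entropy, which is exponentially mixing by \cite{BCS}.

\subsection{Strategy of proof}
We replace $1_B$ by a function $g$ which has the same integral but is {\it uniformly small}, and which cannot be distinguished from $1_B$ by the past of the orbit. The Birkhoff sum of $g$ then acts as a compensator for the number of visits to $B$. By a classical principle \cite{Fr,TB}, the visits are Poisson as soon as the compensator is nearly deterministic. Since $g$ is small, this is a law of large numbers. It therefore follows from pair correlations, provided that $g$ is regular enough for \eqref{mix} to apply.

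When $\mu$ is smooth, we obtain $g$ by averaging $1_B$ in an unstable direction. In general, we observe the orbit with a precision comparable to the radius $r$ of $B$, and take for $g$ the conditional probability of being in $B$ given the observations made at least $s$ steps earlier. Two facts are needed, uniformly in $r$. First, this probability is small when $s$ is large. Second, it depends essentially on only $O(\log(1/r))$ observations, which makes it regular. Both hold for every ergodic measure of positive entropy.

The closest precedent known to us is the law of series of Downarowicz and Lacroix \cite{DL}. They used the near independence of the symbols adjacent to successive occurrences of a long word to prove a one-sided bound for the hitting times of most cylinders in a process of positive entropy.

Section \ref{s:prelim} collects preliminaries. The two facts above are proved in section \ref{s:predict}. In section \ref{s:shrinking} we give the criterion for the Poisson law and deduce Theorem \ref{t1}. Theorems \ref{t2} and \ref{t3} are proved in section \ref{s:smooth}, which does not depend on section \ref{s:predict}.

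\section{Preliminaries and notation}\label{s:prelim}

\subsection{Conventions}
Balls are open. We write $a\ll b$ for $a=O(b)$, and $a\asymp b$ for $a\ll b\ll a$. Fix a common Lipschitz constant $\Lambda\ge2$ for $f$ and $f^{-1}$. In sections \ref{s:prelim}--\ref{s:shrinking}, the measure $\mu$ is ergodic and $h:=h_\mu(f)>0$. In particular $\mu$ has no atoms and the periodic points form a null set. Note that $h<\infty$.

\subsection{Averaging over centers}
A set $S$ of diameter less than $t$ lies in $B(x,t)$ for every $x\in S$, so $\int_S\mu(B(x,t))^{-1}d\mu(x)\le1$. A ball of radius $2t$ is covered by $O(1)$ such sets, and $M$ by $O(t^{-d})$. By Fubini's theorem, for $0<t<1$ and $w\ge0$,
\begin{equation}\label{avg}
\int\frac{1}{\mu(B(x,t))}\int_{B(x,2t)}w\,d\mu\;d\mu(x)\ll\mu(w),\qquad
\int\frac{d\mu(x)}{\mu(B(x,t))}\ll t^{-d}.
\end{equation}

\subsection{Partitions}
Embed $M$ smoothly in some $\R^{d'}$.

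\begin{lem}\label{grid}
For each $0<\rho<1$ there is a finite Borel partition $\cQ_\rho$ of $M$ into cells of diameter at most $\rho$ with the following properties, the implied constants being independent of $\rho$.
\begin{enumerate}
\item For $K\ge1$, every ball of radius $K\rho$ meets $O(K^{d'})$ cells.
\item For $t>0$, the set $\partial(\rho,t)=\{y: B(y,t\rho)\not\subset\cQ_\rho(y)\}$ has measure $O(\sqrt t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Intersect $M$ with a randomly translated cubic grid of side $c\rho$, where $c$ is a small constant. The diameter bound and (1) are clear. A given point lies in $\partial(\rho,t)$ with probability $O(t)$. Hence $\sum_{j\ge0}2^{j/2}\mu(\partial(\rho,2^{-j}))$ has bounded expectation, and some translate satisfies (2).
\end{proof}

\subsection{Entropy and unstable manifolds}
We use the following known results.

\begin{enumerate}
\item[(E1)] Since the diameters of the cells tend to zero, $h_\mu(f,\cQ_\rho)\to h$ as $\rho\to0$ \cite[Theorem 8.3]{Wa}.

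\item[(E2)] For a finite-valued ergodic process of entropy $h_0$, let $R_m\ge1$ be the first time at which the initial word of length $m$ recurs. Then $\frac1m\log R_m\to h_0$ almost surely (\cite{OW}, \cite[\S II.5]{Sh}).

\item[(E3)] Let $B_\ell(y,t)$ denote a ball for the metric $\max_{0\le k<\ell}\dist(f^ky,f^ky')$. Ben Ovadia and Rodriguez Hertz \cite{BR} proved that for a.e. $y$,
$$\lim_{a\to0^+}\limsup_{\ell\to\infty}-\tfrac1\ell\log\mu\big(B_\ell(y,e^{-a\ell})\big)=h.$$

\item[(E4)] There is a measurable partition $\xi$ such that $f^{-1}\xi$ refines $\xi$ and $H(f^{-1}\xi\,|\,\xi)=h$, and whose atoms lie in unstable manifolds. In particular there is $\lambda_0>0$ such that, for a.e. $z$ and every $z'\in\xi(z)$,
$$\limsup_{k\to\infty}\tfrac1k\log\dist(f^{-k}z,f^{-k}z')\le-\lambda_0 .$$
See \cite{LS,LY}, and \cite{Br} for the $C^{1+\alpha}$ case.

\item[(E5)] If $[a,b]$ contains no Lyapunov exponent, there is a measurable invariant splitting $T_zM=F(z)\oplus F'(z)$, with projections $\pi_z,\pi'_z$, such that
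$$\|Df^i\pi_z\|\le C(z)e^{ai},\qquad\|Df^{-i}\pi'_z\|\le C(z)e^{-bi}\qquad(i\ge0),$$
where $C(f^{-j}z)=e^{o(j)}$ for a.e. $z$. This is the tempered form of Oseledets' theorem \cite{BP}.
\end{enumerate}

\subsection{Short returns}
The following is well known; compare \cite{Sa}.

\begin{lem}\label{short}
There is $\gamma>0$ such that the measure of
$$\cR_r=\{y:\dist(f^{-k}y,y)<\sqrt r\ \text{ for some }1\le k\le r^{-\gamma}\}$$
tends to zero as $r\to0$.
\end{lem}

\begin{proof}
Fix $\rho_0$ with $h_0=h_\mu(f,\cQ_{\rho_0})>0$, and let $m=\lfloor\log(1/r)/(4\log\Lambda)\rfloor$. Outside a set of measure $O(mr^{1/8})$, we have $f^{-i}y\notin\partial(\rho_0,r^{1/4}/\rho_0)$ for all $0\le i<m$. For such $y$, all points of $B(y,\sqrt r)$ have the same $\cQ_{\rho_0}$-name of length $m$ under $f^{-1}$. By (E2), outside a further set of measure $o(1)$, this name does not recur before time $e^{mh_0/2}$. So we may take $\gamma=h_0/(9\log\Lambda)$.
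\end{proof}

\section{Prediction at small scales}\label{s:predict}

For a given $\rho$, consider the stationary process $Y_k(y)=\cQ_\rho(f^ky)$, $k\in\mathbb Z$. For integers $s,\ell\ge1$ put
$$\cG_s=\sigma(Y_k:k\le-s),\qquad\cG_{s,\ell}=\sigma(Y_k:-s-\ell<k\le-s).$$
The goal of this section is the following theorem, which uses no mixing.

\begin{thm}\label{predict}
Let $\e>0$.
\begin{enumerate}
\item There is $s\ge1$ such that for all sufficiently small $\rho$,
$$\int\max_{Q\in\cQ_\rho}\mu(Q\,|\,\cG_s)\,d\mu\le\e .$$
\item For every $s\ge1$ there is $A\ge1$ such that for all sufficiently small $\rho$, with $\ell=\lceil A\log(1/\rho)\rceil$,
$$\sum_{Q\in\cQ_\rho}\big\|\mu(Q\,|\,\cG_s)-\mu(Q\,|\,\cG_{s,\ell})\big\|_1\le\e .$$
\end{enumerate}
\end{thm}

The point is that $s$ and $A$ do not depend on $\rho$.

\subsection{Logarithmic memory}

\begin{proof}[Proof of Theorem \ref{predict}(2)]
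Put $a_\ell=H(Y_0\,|\,Y_{-1},\dots,Y_{-\ell})$. This sequence decreases to $a_\infty=h_\mu(f,\cQ_\rho)$, and $a_\ell\le\frac1\ell H(Y_0,\dots,Y_{\ell-1})$. Let $W=(Y_{1-s},\dots,Y_0)$. By the monotonicity of conditional mutual information and the chain rule,
$$H(Y_0|\cG_{s,\ell})-H(Y_0|\cG_s)\le H(W|\cG_{s,\ell})-H(W|\cG_s)\le s(a_\ell-a_\infty).$$
By the inequalities of Pinsker and Jensen, the sum in (2) is thus at most $\sqrt{2s(a_\ell-a_\infty)}$. In view of (E1), it suffices to find, for each $0<\beta<1/4$, a constant $A$ such that
\begin{equation}\label{names}
H(Y_0,\dots,Y_{\ell-1})\le(h+O(\beta))\,\ell
\end{equation}
for small $\rho$, with an implied constant independent of $\beta$.

By (E3) there is $a>0$ such that, for large $\ell$, the set
$$X_\ell=\{y:\mu(B_\ell(y,e^{-a\ell}))\ge e^{-(h+\beta)\ell}\}$$
has measure at least $1-\beta$. Let $S\subset X_\ell$ be a maximal $2e^{-a\ell}$-separated set for the metric in (E3). Then $\#S\le e^{(h+\beta)\ell}$. Take $A=\max(1,2/a)$, so that $e^{-a\ell}\le\rho^2$.

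If $y\in X_\ell$ and $f^ky\notin\partial(\rho,3\rho)$ for $0\le k<\ell$, then $y$ has the same name $(Y_0,\dots,Y_{\ell-1})$ as some point of $S$. The second condition excludes a set of measure $O(\ell\sqrt\rho)=o(1)$. So for small $\rho$, at most $e^{(h+\beta)\ell}$ names carry a mass of at least $1-2\beta$. By Lemma \ref{grid}(1), there are $O(\rho^{-d'})$ possibilities for $Y_0$, and $O(1)$ for $Y_{k+1}$ given $Y_k$. As $\ell\ge\log(1/\rho)$, the total number of names is at most $C^\ell$, with $C$ independent of $\beta$. Therefore
$$H(Y_0,\dots,Y_{\ell-1})\le\log2+(h+\beta)\ell+2\beta\ell\log C,$$
which proves \eqref{names}.
\end{proof}

\subsection{Linearization along backward orbits}
For part (1), we must exclude that the conditional measures on unstable manifolds look atomic throughout a long range of scales near $\rho$. We first show that their contraction under $f^{-k}$ is governed by the norm of a linear cocycle.

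Let $\mu_z$ be the conditional measure of $\mu$ on the atom $\xi(z)$ from (E4). By {\it almost every pair} $(z,z')$ we refer to the symmetric measure $d\mu_z(z')\,d\mu(z)$. Write
$$D_k(z,z')=\dist(f^{-k}z,f^{-k}z').$$

\begin{lem}\label{linear}
There are $\lambda>0$, a nonzero measurable $Df$-invariant subbundle $V$ of $TM$, and vectors $v(z,z')\in V(z)$, with the following properties. Put $N_k(z)=\|Df^{-k}|_{V(z)}\|$.
\begin{enumerate}
\item For a.e. $z$, the support of the law of $v(z,\cdot)$ under $\mu_z$ spans $V(z)$, and $N_k(z)\le e^{-\lambda k+o(k)}$.
\item For almost every pair, $D_k(z,z')\ll N_k(z)$ and $N_k(z')\asymp N_k(z)$.
\item For almost every pair with $v(z,z')\ne0$, we have $D_k(z,z')\asymp|Df^{-k}v(z,z')|$.
\end{enumerate}
The implied constants depend on the pair but not on $k\ge0$.
\end{lem}\begin{proof}
Let $\lambda$ be the essential infimum, over pairs, of $\chi(z,z')=\liminf_k-\frac1k\log D_k(z,z')$. By (E4), $\lambda\ge\lambda_0$. Since $h>0$, the pairs with $z\ne z'$ have positive measure, and they satisfy $\chi\le\log\Lambda$. So $\lambda<\infty$. Choose an interval
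$$[\lambda'-\delta,\lambda'+\delta]\subset(\lambda,(1+\alpha)\lambda),\qquad\delta>0,$$
containing no Lyapunov exponent, and apply (E5) to it. The first bound in (E5) gives
\begin{equation}\label{slow}
e^{\lambda'k}|Df^{-k}v|\to\infty\qquad\text{for all }v\in F(z)\setminus\{0\}.
\end{equation}

For a typical pair and all $k$ beyond some $k_0$, put $u_k=\exp_{f^{-k}z}^{-1}(f^{-k}z')$. Then $u_k=Df^{-1}u_{k-1}+w_k$, where
$$|w_k|\ll|u_{k-1}|^{1+\alpha}\ll e^{-(\lambda'+\delta)k}.$$
By (E5), the limit
$$v(z,z')=\lim_{k\to\infty}Df^k\pi u_k=Df^{k_0}\pi u_{k_0}+\sum_{j>k_0}Df^j\pi w_j\ \in F(z)$$
exists, and both of the vectors
\begin{align*}
\pi u_k-Df^{-k}v(z,z')&=-\sum_{j>k}Df^{j-k}\pi w_j,\\
\pi'u_k&=Df^{-(k-k_0)}\pi'u_{k_0}+\sum_{k_0<j\le k}Df^{-(k-j)}\pi'w_j
\end{align*}
have norm at most $e^{-(\lambda'+\delta)k+o(k)}$. Hence
\begin{equation}\label{asym}
u_k=Df^{-k}v(z,z')+o(e^{-\lambda'k}).
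\end{equation}
It follows from the definition that $v(fz,fz')=Df\,v(z,z')$.

Let $V(z)$ be the span of the support of the law of $v(z,\cdot)$. As $H(f^{-1}\xi|\xi)<\infty$, the atom of $f^{-1}\xi$ containing $z$ has positive $\mu_z$-measure for a.e. $z$. Its conditional measure $f^{-1}_*\mu_{fz}$ is thus absolutely continuous with respect to $\mu_z$, and so $Df^{-1}V(fz)\subset V(z)$. By invariance and ergodicity of $\mu$, the dimension of $V$ is constant and this inclusion is an equality. The pairs with $\chi<\lambda'$ have positive measure, and $v(z,z')\ne0$ for them by \eqref{asym}. Hence $V\ne0$.

By \eqref{asym}, the space $V(z)$ is spanned by vectors $v$ with $|Df^{-k}v|\le e^{-\lambda k+o(k)}$. This proves (1). Since $D_k(z,z')=|u_k|$, part (3) and the first bound in (2) follow from \eqref{slow} and \eqref{asym}.

Finally, given a typical pair, sample $z_1,z_2,\dots$ independently from $\mu_z=\mu_{z'}$. Almost surely, finitely many nonzero vectors $v(z',z_i)$ span $V(z')$. Taking maxima over these indices,
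$$N_k(z')\ll\max_iD_k(z',z_i)\le D_k(z,z')+\max_iD_k(z,z_i)\ll N_k(z).$$
The reverse inequality follows by symmetry.
\end{proof}

The invariance of $V$ gives
\begin{equation}\label{submult}
N_{k+i}(z)\le N_i(f^{-k}z)\,N_k(z),\qquad N_{k+1}(fz)\ge\Lambda^{-1}N_k(z).
\end{equation}

\subsection{Displacements of a prescribed size}
We now move an arbitrary set along unstable manifolds by a prescribed distance, with a controlled loss of measure.

\begin{prop}\label{move}
For every $\beta>0$ there are $c>0$ and $K\ge1$ with the following property. For every $0<\sigma<1$ and every Borel set $E$ with $\mu(E)\ge\beta$, there is a set $E^*$ with $\mu(E^*)\ge c$ such that each $y'\in E^*$ has a partner $y\in E$ satisfying
\begin{equation}\label{partner}
\dist(y,y')\ge\sigma/K,\qquad D_i(y,y')\le K\sigma e^{-\lambda i/2}\quad\text{for all }i\ge0 .
\end{equation}
\end{prop}

\begin{proof}
Let $X(C)=\{y:N_i(y)\le Ce^{-\lambda i/2}\text{ for all }i\ge0\}$. By Lemma \ref{linear}(1), almost every point lies in some $X(C)$. Fix $C_0$ with $\mu(X(C_0))\ge1-\beta/2$.

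{\it Step 1: passing to unit scale.}
Almost every $y$ visits $X(C_0)$ infinitely often. So there is a least $k=k(y)\ge1$ with $N_k(f^ky)\le\sigma$. Put
$$Z_k=f^k\{y\in E\cap X(C_0):k(y)=k\}.$$
Then $\sum_k\mu(Z_k)\ge\beta/2$, and \eqref{submult} gives
\begin{equation}\label{level}
\sigma/\Lambda<N_k(z)\le\sigma\qquad\text{for }z\in Z_k.
\end{equation}
If $z\in Z_k\cap Z_{k+i}$ with $i\ge0$, then $f^{-k}z\in X(C_0)$, so $\sigma/\Lambda<N_{k+i}(z)\le C_0e^{-\lambda i/2}\sigma$. Thus every point lies in at most $m_0$ of the sets $Z_k$, where $m_0$ is independent of $\sigma$ and $E$.

{\it Step 2: good pairs.}
Call a pair $(z,z')$ {\it $(R,k)$-good} if
\begin{enumerate}
\item[(a)] $z'\in X(R)$, and for all $j\ge0$ we have $D_j(z,z')\le RN_j(z)$ and $R^{-1}\le N_j(z')/N_j(z)\le R$;
\item[(b)] $D_k(z,z')\ge N_k(z)/R$.
\end{enumerate}
We claim that for a.e. $z$ and all sufficiently large $R$,
\begin{equation}\label{good}
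\mu_z\{z':(z,z')\text{ is $(R,k)$-good}\}\ge1/R\qquad\text{for all }k .
\end{equation}
Choose a basis $(e_i)$ of $V(z)$ in the support of the law of $v(z,\cdot)$. There is $0<c_1<\min_i|e_i|$ such that $\max_i|Df^{-k}e_i|\ge2c_1N_k(z)$ for all $k$. The sets $S_i=\{z':|v(z,z')-e_i|<c_1\}$ have positive $\mu_z$-measure. For each $k$, the inequality $|Df^{-k}v(z,z')|\ge c_1N_k(z)$ holds throughout one of them. By Lemma \ref{linear}, if $R$ is large then every $S_i$ has a subset of measure at least $1/R$ on which (a) holds and
$$D_j(z,z')\ge(c_1R)^{-1}|Df^{-j}v(z,z')|\qquad\text{for all }j.$$
This proves the claim.

Fix $R$ so that the set $Z$ of points satisfying \eqref{good} has measure at least $1-\beta/(4m_0)$. This choice is independent of $\sigma$ and $E$, and $\sum_k\mu(Z_k\cap Z)\ge\beta/4$.

{\it Step 3: returning to scale $\sigma$.}
Let $Z_k'$ be the set of $z'$ such that $(z,z')$ is $(R,k)$-good for a set of $z\in Z_k\cap Z$ of positive $\mu_{z'}$-measure. The good pairs with $z\in Z_k\cap Z$ have measure at least $\mu(Z_k\cap Z)/R$. Since the measure on pairs is symmetric, it follows that $\mu(Z_k')\ge\mu(Z_k\cap Z)/R$.

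Put $E^*=\bigcup_kf^{-k}Z_k'$. If $y'$ lies in both $f^{-k}Z'_k$ and $f^{-k-i}Z'_{k+i}$ with $i\ge0$, then (a), \eqref{submult} and \eqref{level} give
$$\frac{\sigma}{\Lambda R}\le N_{k+i}(f^{k+i}y')\le N_k(f^ky')\,N_i(f^{k+i}y')\le R^2\sigma e^{-\lambda i/2}.$$
So the multiplicity of the union is at most some $m_1$ independent of $\sigma$ and $E$. Hence $\mu(E^*)\ge c:=\beta/(4Rm_1)$.

For $y'=f^{-k}z'$ with $z'\in Z_k'$, choose $z\in Z_k$ such that $(z,z')$ is $(R,k)$-good, and let $y=f^{-k}z\in E\cap X(C_0)$. Then $\dist(y,y')=D_k(z,z')\ge\sigma/(\Lambda R)$, and
$$D_i(y,y')=D_{k+i}(z,z')\le RN_i(y)N_k(z)\le RC_0\,\sigma e^{-\lambda i/2}.$$
This is \eqref{partner} with $K=R\max(\Lambda,C_0)$.
\end{proof}

\subsection{Unpredictability}

\begin{proof}[Proof of Theorem \ref{predict}(1)]
Take $c$ and $K$ from Proposition \ref{move} with $\beta=\e/2$. Fix an integer $m>1/c$, and put $\sigma_j=(4K^2)^j\rho$ for $1\le j\le m$. We take $\rho$ so small that $\sigma_m<1$. By Lemma \ref{grid}(2), there is $s$, independent of $\rho$, such that the set
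$$W=\bigcup_{i\ge s}f^i\,\partial\big(\rho,\,2K(4K^2)^me^{-\lambda i/2}\big)$$
has measure at most $\e/2$.

Let $\widehat Q(y)$ be a cell maximizing $\mu(Q|\cG_s)(y)$, chosen as a Borel function of the sequence $(Y_k(y))_{k\le-s}$. The integral to be estimated equals the measure of $E_0=\{y:y\in\widehat Q(y)\}$. Suppose that $\mu(E_0)>\e$. Apply Proposition \ref{move} to $E=E_0\setminus W$ and $\sigma=\sigma_j$, and call the resulting set $E_j^*$.

Let $y'\in E_j^*$ and let $y\in E$ be its partner. Since $y\notin W$, the points $f^{-i}y$ and $f^{-i}y'$ lie in the same cell for every $i\ge s$. Thus $\widehat Q(y')=\widehat Q(y)$, and this cell contains $y$. By \eqref{partner},
$$\sigma_j/K-\rho\le\dist(y',\widehat Q(y'))\le K\sigma_j .$$
As $\sigma_{j+1}/K-\rho>K\sigma_j$, the sets $E^*_1,\dots,E^*_m$ are pairwise disjoint. Each has measure at least $c>1/m$, which is impossible.
\end{proof}

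\section{Shrinking target problems}\label{s:shrinking}

\subsection{A criterion for the Poisson law}
Let $\psi,g:M\to[0,1]$ be measurable. By a {\it test function} for $(\psi,g)$ we mean a function
$$\Phi=F(\psi\circ f^{-1},g\circ f^{-1},\dots,\psi\circ f^{-n},g\circ f^{-n}),$$
where $n\ge1$ and $F:[0,1]^{2n}\to[-1,1]$ is $1$-Lipschitz for the $\ell^1$ norm. Let $B$ be a set of measure $b>0$. We call $(\psi,g)$ an {\it $\e$-proxy} for $B$ if the following hold.
\begin{enumerate}
\item[(P1)] $\|\psi-1_B\|_1\le\e b$ and $g\le\e$.
\item[(P2)] $\big|\int(\psi-g)\Phi\,d\mu\big|\le\e b$ for every test function $\Phi$.
\item[(P3)] There is $0\le g'\le g$ with $\mu(g-g')\le\e b$ and
$$\int g'\cdot g'\circ f^k\,d\mu\le(1+\e)b^2\qquad\text{for all }k\ge1.$$
\end{enumerate}

\begin{prop}\label{criterion}
For every choice of intervals and every $\beta>0$ there is $\e>0$ such that $\Delta(B)\le\beta$ whenever $0<\mu(B)\le\e$ and $B$ has an $\e$-proxy.
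\end{prop}

\begin{proof}
Let $T\ge1$ be such that the intervals lie in $[0,T]$, and let $\e<1$. Implied constants depend only on the intervals. For $z_1,\dots,z_m\in[0,1]$ put $\varphi=\sum_jz_j1_{I_j}$ and
$$\varphi_k=\varphi(kb),\qquad n=\lfloor T/b\rfloor,\qquad J=b\sum_{k=1}^n\varphi_k=\sum_jz_j|I_j|+O(\e).$$
Note that $J\le T$. Define
$$P_k=\prod_{i=1}^k(1-\varphi_i\,\psi\circ f^i),\qquad S_k=\sum_{i=1}^k\varphi_i\,g\circ f^i .$$
By (P1), $\mu(P_n)$ differs by $O(\e)$ from the generating function $\int\prod_j(1-z_j)^{\mathcal N_j}d\mu$. For integer valued random vectors, convergence of generating functions to that of a probability law implies convergence in total variation. It therefore suffices to prove that
\begin{equation}\label{gen}
\mu(P_n)=e^{-J}+O(\sqrt\e).
\end{equation}

By (P1), and (P2) with $\Phi=1$, we have $|\mu(g)-b|\le2\e b$. Let $S'$ be defined as $S_n$, with $g'$ in place of $g$. By (P3) and the bound $g'\le\e$,
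$$\|S_n-S'\|_1\ll\e,\qquad\mu(S')=J+O(\e),\qquad\mu(S'^2)\le\e\mu(S')+(1+\e)J^2 .$$
Hence $\|S'-J\|_2^2\ll\e$, and
\begin{equation}\label{lln}
\|S_n-J\|_1\ll\sqrt\e .
\end{equation}

Let $\omega:[0,\infty)\to[0,1]$ be equal to $1$ on $[0,T+1]$, equal to $0$ on $[T+2,\infty)$, and linear in between. Put $U_k=P_ke^{S_k}$, so that $U_0=1$, and let
$$c_k=\omega(S_{k-1}),\qquad Z=\sum_{k=1}^nc_k(U_k-U_{k-1}).$$
Since $g\le\e$,
$$U_k-U_{k-1}=U_{k-1}\cdot\big(\varphi_k(g-\psi)+O(\e(g+\psi))\big)\circ f^k.$$
The function $t\mapsto\omega(t)e^t$ is bounded and Lipschitz. Thus $(c_kU_{k-1})\circ f^{-k}$ is a bounded multiple of a test function. By (P2), each term of $Z$ has integral $O(\e b)$, so $|\mu(Z)|\ll\e$.

Setting $c_{n+1}=0$ and summing by parts gives $Z=\sum_{k=1}^n(c_k-c_{k+1})(U_k-1)$. The $c_k$ decrease, and $0\le U_k\le e^{T+3}$ whenever $c_k>0$. So $|Z|\le e^{T+3}$. On the set $\{S_n\le T+1\}$ we have $Z=P_ne^{S_n}-1$, and off this set $|S_n-J|\ge1$. In both cases
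$$|Z-(P_ne^J-1)|\ll|S_n-J|.$$
Integrating and using \eqref{lln} proves \eqref{gen}.
\end{proof}

\subsection{The Poisson law for most balls}

\begin{proof}[Proof of Theorem \ref{t1}]
Fix $0<\e<1$, and give $M\times[r,2r]$ the probability measure $d\mu(x)\,dt/r$. Since $\mu$ has no atoms, $\sup_x\mu(B(x,2r))\to0$. By Proposition \ref{criterion}, it is enough to show that for small $r$, the ball $B=B(x,t)$ has an $\e$-proxy for all $(x,t)$ outside a set of measure $2\e$.

{\it Step 1: the construction.}
We will choose $\delta\in(0,1)$, $s$ and $A$, in this order, and then let $r\to0$. Put $\rho=\delta r$ and $\ell=\lceil A\log(1/\rho)\rceil$. Let $b=\mu(B)$, and let $B'$ be the union of the cells of $\cQ_\rho$ contained in $B$. Define
$$\psi=1_{B'},\qquad G=\mu(B'\,|\,\cG_s),\qquad G'=\mu(B'\,|\,\cG_{s,\ell}),\qquad g=\min(G',\e).$$
We take $G'$ to be constant on the atoms of the finite algebra $\cG_{s,\ell}$, and zero on the null ones. Both $\sigma$-algebras contain the sets $f^sQ$, $Q\in\cQ_\rho$, which have diameter at most $\Lambda^s\rho$. Hence $\psi$, $G$ and $g$ vanish outside
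$$U=B(x,(2+\Lambda^s)r).$$
For small $r$, the diameter of $U$ is less than $\sqrt r$ and $s\le r^{-\gamma}$, where $\gamma$ is given by Lemma \ref{short}.

Consider the four errors
$$e_1=\mu(B\setminus B'),\quad e_2=\int_{\{G>\e\}}G\,d\mu,\quad e_3=\|G-G'\|_1,\quad e_4=\int_{\cR_r}(\psi+G)\,d\mu .$$
Observe that $\|G-g\|_1\le e_2+e_3$.

{\it Step 2: the errors are small on average.}
We estimate the mean of $e_i/b$ over $(x,t)$ by means of \eqref{avg}. The implied constants in this step are independent of $\e,\delta,s,A$ and $r$.

Every $y\in B\setminus B'$ satisfies $t-\rho\le\dist(x,y)<t$. So the average of $e_1/b$ over $t$ is at most $\delta\mu(B(x,2r))/\mu(B(x,r))$, and its mean is $O(\delta)$.

Let $w=\max_Q\mu(Q|\cG_s)$. The ball $B$ contains $O(\delta^{-d'})$ cells, so $G\ll\delta^{-d'}w$. Therefore
$$e_2=\mu(B'\cap\{G>\e\})\ll\e^{-1}\delta^{-d'}\int_Bw\,d\mu ,$$
and the mean of $e_2/b$ is $O(\e^{-1}\delta^{-d'}\mu(w))$.

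Let $w'$ be equal to $\|\mu(Q|\cG_s)-\mu(Q|\cG_{s,\ell})\|_1/\mu(Q)$ on each cell $Q$ of positive measure. Then $e_3\le\int_Bw'\,d\mu$. So the mean of $e_3/b$ is $O(\mu(w'))$, and $\mu(w')$ is the sum in Theorem \ref{predict}(2).

Finally, $e_4=\int_{B'}\big(1_{\cR_r}+\mu(\cR_r|\cG_s)\big)\,d\mu$. So the mean of $e_4/b$ is $O(\mu(\cR_r))$.

Choose $\delta$, then $s$ by Theorem \ref{predict}(1), and then $A$ by Theorem \ref{predict}(2), so that for small $r$ the first three means are at most $\e^2/8$. By Lemma \ref{short}, the same holds for the fourth. By Markov's inequality and the second bound in \eqref{avg}, outside a set of $(x,t)$ of measure $\e+O(r)$ we have
\begin{equation}\label{errors}
e_1+e_2+e_3+e_4\le\e b/2\qquad\text{and}\qquad b\ge r^{d+1}.
\end{equation}

{\it Step 3: verification.}
Assume \eqref{errors}. Then (P1) holds.

Let $\Phi$ be a test function, and let $\Phi_0$ be obtained from it by replacing the arguments $\psi\circ f^{-k}$, $1\le k<s$, by zero. All the remaining arguments are $\cG_s$-measurable, so $\int(\psi-G)\Phi_0\,d\mu=0$. Moreover $\Phi=\Phi_0$ on $U\setminus\cR_r$. Hence
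$$\Big|\int(\psi-g)\Phi\,d\mu\Big|\le2e_4+\|G-g\|_1\le\e b,$$
which is (P2).

For (P3) take $g'=g\,1_{M\setminus\cR_r}$. Then $\mu(g-g')\le e_4+\|G-g\|_1\le\e b$. If $1\le k\le r^{-\gamma}$ and both $y$ and $f^ky$ lie in $U$, then $f^ky\in\cR_r$. So $g'\cdot g'\circ f^k=0$ for these $k$.

For larger $k$ we majorize $g$ by a Lipschitz function. Put $\sigma=\rho^{2d+5}\Lambda^{-s-\ell}$ and
$$g^+(y)=\sup_{z\in M}\big(g(z)-\dist(y,z)/\sigma\big).$$
Then $g\le g^+\le1$, and $\|g^+\|_{\Lip}\le1+1/\sigma$ is bounded by a fixed power of $1/r$. Suppose that $f^{-i}y\notin\partial(\rho,\rho^{2d+4})$ for $s\le i<s+\ell$. Then $B(y,\sigma)$ lies in one atom of $\cG_{s,\ell}$, so $g^+(y)=g(y)$. It follows that
$$\mu(g^+)\le\mu(g)+O(\ell\rho^{d+2})\le(1+o(1))\,b .$$
By superpolynomial mixing, uniformly for $k>r^{-\gamma}$,
$$\int g'\cdot g'\circ f^k\,d\mu\le\mu(g^+)^2+\theta(k)\|g^+\|_{\Lip}^2\le(1+o(1))\,b^2+o(r^{2d+2}).$$
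For small $r$ this is at most $(1+\e)b^2$, uniformly in $(x,t)$. This proves (P3), and the theorem.
\end{proof}

\section{Smooth measures}\label{s:smooth}

In this section $\mu$ is smooth, so that $\mu(B(x,r))\asymp r^d$ for $0<r\le1$.

\subsection{The Poisson law at almost every center}
Assume the hypotheses of Theorem \ref{t2}. Then $\mu$ is ergodic, and by Ruelle's inequality it has a positive Lyapunov exponent. We use Pesin's unstable manifold theorem and absolute continuity theorem \cite[Chapters 7 and 8]{BP} in the following form.

Up to a null set, $M$ is covered by countably many {\it boxes}. A box is a set which, in a smooth chart with values in $\R^q\times\R^{d-q}$, $q\ge1$, is a disjoint union of graphs,
$$\mathcal B=\{(t,\zeta_a(t)):t\in O,\ a\in\mathcal A\}.$$
Here $O\subset\R^q$ is an open ball, $\mathcal A$ is a compact metric space, and $a\mapsto\zeta_a$ is continuous in the $C^1$ topology. Moreover:
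\begin{itemize}
\item there are $C,\kappa>0$ such that $\dist(f^{-k}y,f^{-k}y')\le Ce^{-\kappa k}\dist(y,y')$ for all $k\ge0$ and all $y,y'$ on the same graph;
\item $\mu|_{\mathcal B}$ is absolutely continuous with respect to the measure $\mathsf m=dt\,d\nu(a)$ on $\mathcal B$, for some finite measure $\nu$ on $\mathcal A$.
\end{itemize}
Let $w$ be the density of $\mu|_{\mathcal B}$ with respect to $\mathsf m$. By the Lebesgue--Besicovitch differentiation theorem, for $\mu$-a.e. $x\in\mathcal B$ we have $0<w(x)<\infty$ and $|\mu-w(x)\mathsf m|=o(\mathsf m)$ on small Euclidean balls about $x$. Therefore
\begin{equation}\label{density}
\mathsf m(B(x,r))\ll_x r^d,\qquad|\mu-w(x)\mathsf m|\big(B(x,r)\big)=o(r^d).
\end{equation}

Fix exponents $(2d+2)/p<\gamma<\gamma'<d$. The next lemma is a standard recurrence estimate; compare \cite{Sa}.

\begin{lem}\label{recur}
Almost every point lies in one of the sets
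$$X_j=\{y:\dist(f^ky,y)\ge j^{-1}k^{-1/\gamma'}\text{ for all }k\ge1\},\qquad j\ge1.$$
\end{lem}

\begin{proof}
Cover $M$ by $O(t^{-d})$ balls of radius $t$, and apply \eqref{mix} to bump functions majorizing the doubles of these balls. This gives
$$\mu\{y:\dist(f^ky,y)<t\}\ll t^d+t^{-d-2}k^{-p}.$$
For $t=k^{-1/\gamma'}$ the right side is summable, because $d/\gamma'>1$ and $p>(2d+2)/\gamma'>1+(d+2)/\gamma'$. The claim follows from the Borel--Cantelli lemma, since the periodic points form a null set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Almost every point $x$ is nonperiodic, is a density point of some $X_j$, and lies in a box $\mathcal B$ for which \eqref{density} holds. Fix such an $x$ and $\e>0$. By Proposition \ref{criterion}, it suffices to find an $\e$-proxy for $B=B(x,r)$ for all small $r$. Put $b=\mu(B)$.

Let $\psi$ be a function with $1_B\le\psi\le1_{B(x,(1+\delta)r)}$ and Lipschitz constant at most $1/(\delta r)$. We fix $\delta\in(0,1)$ so small that $\mu(\psi)^2\le(1+\e/2)b^2$ for small $r$. Work in the chart of the box, and write $x=(t_0,\zeta_{a_0}(t_0))$. Let $e_1$ be the first basis vector of $\R^q$, and let $e=(e_1,\partial_1\zeta_{a_0}(t_0))$. Define
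$$g(y)=\frac1{Kr}\int_0^{Kr}\psi(y+se)\,ds,$$
extended by zero outside the chart. Then $g\ll_x1/K$, so (P1) holds once we fix $K$ large enough. From now on, constants may depend on $x,\delta$ and $K$. Both $\psi$ and $g$ have Lipschitz norm $O(1/r)$.

For (P2), consider the translations along the graphs,
$$\sigma_s(t,\zeta_a(t))=(t+se_1,\zeta_a(t+se_1)),\qquad0\le s\le Kr .$$
They are defined on $\mathcal B$ near $x$, and they preserve $\mathsf m$. Choose a constant $K'$ such that $U=B(x,K'r)$ contains the supports of $g$, $\psi(\cdot+se)$ and $\psi\circ\sigma_s$ for all these $s$. By the $C^1$ continuity of the graphs, $\sigma_sy=y+se+o(r)$ uniformly for $y\in U\cap\mathcal B$. Hence
\begin{equation}\label{psi}
\psi(y+se)=\psi(\sigma_sy)+o(1).
\end{equation}
As $x$ is not periodic, there is $k(r)\to\infty$ such that $f^{-k}y$ and $f^{-k}\sigma_sy$ lie outside $U$ for all these $y,s$ and all $1\le k<k(r)$. Therefore every test function satisfies
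\begin{equation}\label{Phi}
|\Phi(y)-\Phi(\sigma_sy)|\ll\sum_{k\ge k(r)}r^{-1}\dist(f^{-k}y,f^{-k}\sigma_sy)\ll e^{-\kappa k(r)}=o(1).
\end{equation}
Combining \eqref{density}, \eqref{psi} and \eqref{Phi}, we get, uniformly in $s$ and $\Phi$,
\begin{align*}
\int\psi(y+se)\Phi(y)\,d\mu(y)&=w(x)\int(\psi\Phi)\circ\sigma_s\,d\mathsf m+o(r^d)\\
&=w(x)\int\psi\Phi\,d\mathsf m+o(r^d)=\int\psi\Phi\,d\mu+o(r^d).
\end{align*}
Averaging over $s$ gives $\int(\psi-g)\Phi\,d\mu=o(b)$. This proves (P2), and also shows that $\mu(g)=\mu(\psi)+o(b)$.

For (P3) take $g'=g\,1_{X_j}$. Since $x$ is a density point of $X_j$, we have $\mu(g-g')=o(b)$. If $y\in X_j$ and $1\le k\le r^{-\gamma}$, then $\dist(f^ky,y)\ge r^{\gamma/\gamma'}/j$, which exceeds the diameter of $U$ for small $r$. So $g'\cdot g'\circ f^k=0$ for these $k$. For $k>r^{-\gamma}$ and small $r$, \eqref{mix} gives
$$\int g'\cdot g'\circ f^k\,d\mu\le\mu(g)^2+O(r^{p\gamma-2})\le(1+\e)b^2,$$
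because $p\gamma-2>2d$.
\end{proof}

\subsection{The Borel--Cantelli lemma at every center}
Now assume that $\mu$ is exponentially mixing. Every annulus of width $\sigma$ has measure $O(\sigma)$. Approximating indicator functions by Lipschitz functions, we therefore find $\eta>0$ such that for all balls $B,B'$ and all $k\ge0$,
\begin{equation}\label{balls}
|\mu(B\cap f^{-k}B')-\mu(B)\mu(B')|\ll e^{-\eta k}.
\end{equation}
For a ball of radius $r<1$, this estimate controls the times beyond
$$L=L(r)=\lceil(d+1)\eta^{-1}\log(1/r)\rceil .$$
The logarithmic loss in \cite{KO} comes from using the trivial bound at the earlier times. The next proposition shows that, in the smooth setting, exponential mixing controls these times too.

\begin{prop}\label{early}
Uniformly over all balls $B=B(x,r)$ with $r$ sufficiently small,
$$\sum_{k=0}^L\mu(B\cap f^{-k}B)\ll\mu(B).$$
\end{prop}

\begin{proof}
Put $c=\eta/(32(d+1))$ and $\ell=\lfloor\beta\log(1/r)\rfloor\le L$, where $\beta>0$ is a small constant. Suppose that $1\le k\le\ell$ and $B\cap f^{-k}B\ne\emptyset$. Consider the map $F=\exp_x^{-1}\circ f^k\circ\exp_x$ on the ball $\{|v|<\sqrt r\}\subset T_xM$. We have $|F(0)|\le(1+\Lambda^k)r$. By the chain rule, the $\alpha$-H\"older constant of $DF$ is at most $e^{O(k)}$. So if $\beta$ is small enough, $F$ is well defined and
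\begin{equation}\label{affine}
|F(0)|\le r^{3/4},\qquad\|DF(v)-DF(0)\|\le r^{\alpha/4}\quad\text{for }|v|<\sqrt r .
\end{equation}

We claim that $a:=\|DF(0)\|\ge e^{ck}$. Otherwise, for small $r$, the map $F$ is $e^{2ck}$-Lipschitz. Let $j=\lceil L/k\rceil$, so that $L\le jk\le2L$. By induction, for $|v|<r$ and $0\le i\le j$,
$$|F^i(v)|\le(i+1)e^{2cki}r^{3/4}\le(L+1)e^{4cL}r^{3/4}<\sqrt r,$$
where we used $e^{4cL}\ll r^{-1/8}$. Thus $f^{jk}B\subset B(x,\sqrt r)$. Then \eqref{balls} gives
$$\mu(B)\le\mu(B)\mu(B(x,\sqrt r))+O(r^{d+1}),$$
which is false for small $r$. This proves the claim.

Choose unit vectors $e,e'$ with $DF(0)e=ae'$. By \eqref{affine}, the derivative of $\langle F,e'\rangle$ in the direction $e$ is at least $a/2$. Hence every line parallel to $e$ meets $\{|v|<r,\ |F(v)|<r\}$ in a set of length at most $4r/a$. By Fubini's theorem,
$$\mu(B\cap f^{-k}B)\ll e^{-ck}\mu(B)\qquad\text{for all }1\le k\le\ell .$$

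Let $S_n=\sum_{k=1}^n1_B\circ f^k$. The last bound gives $\|S_\ell\|_2^2\ll\ell\mu(B)$. Since $L\asymp\ell$, the triangle inequality gives $\|S_{2L}\|_2^2\ll L\mu(B)$. On the other hand, expanding the square shows that $\|S_{2L}\|_2^2\ge L\sum_{k=0}^L\mu(B\cap f^{-k}B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $B_1\supset B_2\supset\cdots$ be balls. We claim that, with a uniform implied constant,
\begin{equation}\label{quasi}
\sum_{k\ge0}\max\big\{0,\ \mu(B_i\cap f^{-k}B_{i+k})-\mu(B_i)\mu(B_{i+k})\big\}\ll\mu(B_i).
\end{equation}
If the radius $r$ of $B_i$ is bounded below by a fixed constant, this follows from \eqref{balls}. Otherwise, the terms with $k\le L(r)$ are bounded by Proposition \ref{early}, since $B_{i+k}\subset B_i$. By \eqref{balls}, the remaining terms contribute $O(r^{d+1})$.

Summing \eqref{quasi} over $i$, we get, for all $m\le n$,
$$\Big\|\sum_{k=m}^n\big(1_{B_k}\circ f^k-\mu(B_k)\big)\Big\|_2^2\ll\sum_{k=m}^n\mu(B_k).$$
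For a constant sequence of balls this is (1). By the G\'al--Koksma lemma \cite[Chapter I, Lemma 10]{Sp}, this variance bound implies that for every $\e>0$, almost everywhere,
$$\sum_{k\le n}1_{B_k}\circ f^k=E_n+O\big(E_n^{1/2}(\log E_n)^{3/2+\e}\big).$$
This proves (2).
\end{proof}

\end{document}
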